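\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Horn's coincidence conjecture fails in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47H10, 54H25; Secondary 54F50}

\begin{document}

\begin{abstract}
We construct commuting continuous self-maps $F,G$ of the closed two-dimensional disk with $F(x)\ne G(x)$ for every $x$. Consequently Horn's coincidence conjecture holds for a compact convex set if and only if the set is a point or a segment. The previous counterexample, due to Temur, is infinite-dimensional. Our maps come from commuting coincidence-free maps of a dendrite, whose existence answers a question of Hern\'andez-Guti\'errez and Hoehn. The construction gives any finite number of commuting, pairwise coincidence-free maps. On the three-dimensional ball we also give a real-analytic counterexample.
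\end{abstract}

\maketitle

\section{Introduction}

All maps between topological spaces are continuous. A \emph{coincidence point} of maps $F,G$ is a point $x$ with $F(x)=G(x)$. In 1970 Horn \cite{Horn} conjectured that any two commuting self-maps of a nonempty compact convex subset of a Banach space have a coincidence point.

\subsection*{Previous results}
Horn proved the conjecture for intervals. Following Bellamy's tree-like continuum without the fixed point property \cite{Bellamy}, Oversteegen and Rogers \cite{OR1,OR2} constructed finite trees $T_n$ and coincidence-free maps $f_n,g_n\colon T_{n+1}\to T_n$ with $f_ng_{n+1}=g_nf_{n+1}$. Hern\'andez-Guti\'errez and Hoehn \cite{HH} gave a simpler system of this kind. In these examples the trees change with $n$, and \cite[Question~2]{HH} asks whether there are commuting coincidence-free \emph{self}-maps of a tree, of the simple triod, or of a dendrite. (A \emph{dendrite} is a locally connected metric continuum containing no simple closed curve.)

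In September 2026 Temur \cite{Temur} used the Oversteegen--Rogers system to disprove Horn's conjecture. His convex set is an infinite product of disks in Hilbert space, with one factor for each $T_n$. As far as we know, this is the best previous result, and the conjecture remained open in every finite dimension $d\ge2$. For the problem on the disk see \cite{John,McDowell,Temur}.

\subsection*{New results}
We decide the conjecture for every compact convex set.

\begin{theorem}\label{thm:convex}
Let $K$ be a nonempty compact convex subset of a Banach space, or of any real Hausdorff topological vector space.
\begin{enumerate}
\item[(a)] If $K$ is not contained in a line, then for every $k\ge2$ there are pairwise commuting maps $G_1,\dots,G_k\colon K\to K$ such that $G_1(x),\dots,G_k(x)$ are distinct for every $x\in K$. In particular this holds for the closed unit disk in $\R^2$.
\item[(b)] (Horn) If $K$ is contained in a line, then any two commuting self-maps of $K$ have a coincidence point.
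\end{enumerate}
\end{theorem}

Part (a) follows from the next theorem, which answers the dendrite case of \cite[Question~2]{HH}.

\begin{theorem}\label{thm:dendrite}
For every $k\ge2$ there are a dendrite $X$ and pairwise commuting surjective maps $F_1,\dots,F_k\colon X\to X$ such that $F_1(x),\dots,F_k(x)$ are distinct for every $x\in X$.
\end{theorem}

In dimension three and higher, an independent argument gives analytic examples.

\begin{theorem}\label{thm:analytic}
For every $d\ge3$ there are commuting real-analytic maps $F,G\colon\R^d\to\R^d$, with images in the open unit ball, that have no coincidence point and whose sixth iterates are equal. In particular they restrict to a counterexample on the closed unit ball.
\end{theorem}

We do not settle the question for finite trees or for the simple triod.

\subsection*{Method and sources}
Let $A$ be a suitable large integer. Multiplication by $A,2A,\dots,kA$ induces commuting tent maps on the interval $\R/(t\sim -t\sim t+1)$. These maps send all their coincidence points to the endpoint $0$. To remove the coincidences we split this endpoint into several legs. This much is the idea behind \cite{Bellamy,OR1,OR2,HH}. The difficulty is to obtain one locally connected space, without loops, on which all the maps act.

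We use two devices. First, when $t\in\R$ passes an integer $m$, the leg it visits is determined by the last nonzero digits of $m$ in a composite base $N$. This is a variant of Rado's colouring \cite{Rado}. Second, we fold the line along very short intervals centred at the points of $\Z[1/N]$, which produces a real tree $D$. Apart from a sparse set of exceptions, the choices of legs are well defined on $D$ (Lemma~\ref{lem:key}). The exceptions lie on small branches of $D$ (Lemma~\ref{lem:zero}), and replacing such branches by several copies yields a dendrite (Lemma~\ref{lem:split}).

As in \cite{Temur}, our maps are coordinate shifts, and we pass to convex sets by retraction. Theorem~\ref{thm:analytic} uses a variant of the equivariant maps of degree zero of Conner and Floyd \cite{CF}.

\subsection*{Standard facts}
A \emph{real tree} is a metric space in which any two distinct points $x,y$ are joined by a unique arc $[x,y]$, and this arc is isometric to an interval. We put $[x,x]=\{x\}$. In a real tree $[x,y]\subset[x,z]\cup[z,y]$ for all $x,y,z$. We use the following facts.
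\begin{enumerate}
\item[(T1)] A connected metric space is a real tree if it satisfies the four-point condition
\[d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}\]
for all $x,y,z,w$ \cite[Chapter~3]{Evans}.
\item[(T2)] A metric continuum is a dendrite if and only if any two of its points are separated by a third point. Every subcontinuum of a dendrite is a dendrite \cite[Chapter~X]{Nadler}.
\item[(T3)] Every dendrite embeds in the plane \cite[Chapter~X]{Nadler} and is a retract of every compact metric space containing it \cite[Corollary~13.5, p.~138]{Borsuk}.
\end{enumerate}

\section{Notation and a colouring of the integers}

Fix $k\ge2$ and put
\[N=(2k-1)!,\qquad A=N^8 .\]
Then $N\ge 3k\ge 6$, and each of $1,\dots,2k-1$ divides $N$. For two maps, $N=6$.

Let $W$ be the set of pairs $w=(n,q)$ where $n\ge1$ and $q$ is a product of $n$ factors from $\{1,\dots,k\}$, repetitions allowed. For each $n$ there are finitely many such pairs. Put $u_w=qA^n$. Then
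\begin{equation}\label{eq:u}
q\mid N^n,\qquad N^{8n}\le u_w\le \tfrac13N^{9n}.
\end{equation}

For $t\in\R$, let $\|t\|$ be the distance from $t$ to $\Z$ and let $[t]$ be the nearest integer. The choice of $[t]$ at half-integers will never matter.

For an integer $m\ne0$, let $v(m)$ be the largest $a\ge 0$ with $N^a\mid m$. The \emph{colour} of $m$ is
\[c(m)=\bigl(v(m)\bmod 2,\ \ \{\pm\, mN^{-v(m)}\bmod N^2\}\bigr).\]
Let $C$ be the finite set of colours.

\begin{lemma}\label{lem:colour}
Let $m$ be a nonzero integer.
\begin{enumerate}
\item[(a)] If $m'\equiv\pm m\pmod{N^{v(m)+2}}$, then $m'\neq0$, $v(m')=v(m)$ and $c(m')=c(m)$.
\item[(b)] If $1\le i<j\le k$, then $c(im)\ne c(jm)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from the definitions. For (b), note that $m\mid im\mid Nm$, so $v(m)\le v(im)\le v(m)+1$. The same holds for $jm$. Suppose $c(im)=c(jm)$. By parity, $v(im)$ and $v(jm)$ have a common value $a\ge v(m)$. The second component of the colour then gives $N^{a+2}\mid(j\pm i)m$ for one of the signs. Since $j\pm i$ divides $N$, we get $N^{a+1}\mid m$. This contradicts $a\ge v(m)$.
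\end{proof}

\section{Folding the line}

A pair $(s,t)$ of real numbers is a \emph{folding pair of level $0$} if $\|s\|=\|t\|$. For $\ell\ge1$, a \emph{folding pair of level $\ell$} is a pair
\[(p-r,\ p+r),\qquad p\in N^{-\ell}\Z,\quad 0\le r\le N^{-4\ell}.\]
Let $d$ be the largest pseudometric on $\R$ that satisfies $d(s,t)\le|s-t|$ and vanishes on all folding pairs. It exists because the supremum of all such pseudometrics is again one. Let $(D,d)$ be the associated metric space and $\pi\colon\R\to D$ the natural surjection.

Call a map from $\R$ to a metric space \emph{admissible} if it is Lipschitz and takes equal values at the two points of every folding pair. By maximality of $d$, an admissible map has the form $\bar f\circ\pi$ with $\bar f$ Lipschitz on $D$.

\begin{lemma}\label{lem:tree}
$D$ is a compact real tree.
\end{lemma}

\begin{proof}
The space $D=\pi([0,\frac12])$ is compact and connected. By (T1) it suffices to check the four-point condition. For $L\ge1$, define $d_L$ in the same way as $d$, using only folding pairs of level at most $L$. The $d_L$ decrease and are at least $d$. Their limit is a pseudometric vanishing on all folding pairs, so it equals $d$. It is therefore enough to show that each $d_L$ is pulled back from a finite metric tree.

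Regard $\R$ as a graph with vertex set $\delta\Z$, where $\delta=N^{-4L}$. The identifications of level $0$ turn it into the finite path $[0,\frac12]$. After this, only finitely many $(\ell,p)$ need to be considered, namely those with $1\le\ell\le L$ and $p\in N^{-\ell}\Z\cap[0,1)$. For each of them in turn, identify $p-r$ with $p+r$, first for $r\in[0,\delta]$, then for $r\in[\delta,2\delta]$, and so on up to $r=N^{-4\ell}$. Each step identifies two oriented edges of the current tree that have the same initial vertex. Either they are already the same oriented edge, or the step is a fold in the sense of Stallings \cite{Stallings}. In both cases the result is a tree.

Thus the quotient of $\R$ by the folding pairs of level at most $L$ is a finite tree with edges of length $\delta$, and each edge of $\R$ maps isometrically onto an edge. The pullback of its path metric is at most $d_L$, by maximality. Conversely, $d_L$ descends to this tree and is bounded on each edge by the distance along that edge. Hence it is at most the path metric.
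\end{proof}

Let
\[B=\bigcup_{\ell\ge1}\ \bigcup_{p\in N^{-\ell}\Z\setminus\Z}\,[\,p-N^{-4\ell},\ p+N^{-4\ell}\,].\]
This set is invariant under $t\mapsto-t$ and $t\mapsto t+1$. Writing $|\cdot|$ for Lebesgue measure,
\[\eta:=\bigl|B\cap[0,\tfrac12]\bigr|\le\frac12\sum_{\ell\ge1}N^\ell\cdot2N^{-4\ell}=\frac1{N^3-1}.\]
In particular $\eta\le\frac1{215}$ and $N\eta<\frac14$. Define
\[\lambda(t)=\bigl|\,[0,\|t\|]\setminus B\,\bigr|,\qquad \psi(t)=\max\{0,\ \tfrac1{10}-\lambda(t)\}.\]
Both functions are $1$-Lipschitz, even, $1$-periodic, and constant on every interval contained in $B$. Hence both are admissible. Also
\begin{equation}\label{eq:lambda}
\|t\|-\eta\le\lambda(t)\le\|t\| .
\end{equation}
Since $\lambda$ is a nondecreasing function of $\|t\|$, there is $\eps\in[\frac1{10},\frac18]$ such that
\begin{equation}\label{eq:psi}
\psi(t)>0\iff\|t\|<\eps .
\end{equation}

\begin{lemma}\label{lem:mult}
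Let $w=(n,q)\in W$ and $u=u_w$.
\begin{enumerate}
\item[(a)] If $(p-r,p+r)$ is a folding pair of level $\ell\ge1$ and $up\notin\Z$, then $(up-ur,up+ur)$ is a folding pair and $[up-ur,up+ur]\subset B$.
\item[(b)] There is a Lipschitz map $M_u\colon D\to D$ with $M_u(\pi(t))=\pi(ut)$ for all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\ell'=\ell-8n$. Then $up\in N^{-\ell'}\Z\setminus\Z$, so $\ell'\ge1$. By \eqref{eq:u}, $ur\le N^{9n-4\ell}\le N^{-4\ell'}$.

(b) Multiplication by $u$ sends every folding pair not covered by (a) to a folding pair of level $0$. So $t\mapsto\pi(ut)$ is admissible.
\end{proof}

\section{Most colours are well defined on the folded line}

Let $*$ be a new symbol. For $n\ge1$ and $m\in\Z$ put
\[c_n(m)=\begin{cases}c(m)&\text{if }N^{7n}\nmid m,\\ *&\text{if }N^{7n}\mid m.\end{cases}\]
By Lemma~\ref{lem:colour}(a), $c_n$ is even and has period $N^{7n+1}$. Let $e_a$, $a\in C\cup\{*\}$, be the standard orthonormal basis of $\R^{C\cup\{*\}}=\R^C\oplus\R e_*$.

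\begin{lemma}\label{lem:key}
For every $w=(n,q)\in W$, the map
\[f_w(t)=\psi(u_wt)\,e_{c_n([u_wt])},\qquad t\in\R,\]
is admissible.
\end{lemma}

\begin{proof}
Write $u=u_w$. The map $f_w$ is Lipschitz because $\psi$ is Lipschitz and vanishes near the half-integers. It is even and has period $N^{7n+1}/u=N^{1-n}/q$. So it is invariant under translation by every element of $N^{1-n}\Z$, and under reflection in every point of $N^{1-n}\Z$. This deals with all folding pairs of level at most $n-1$, including level $0$.

Now let $(p-r,p+r)$ be a folding pair of level $\ell\ge n$.

\emph{Case 1: $up\notin\Z$.} By Lemma~\ref{lem:mult}(a), $\psi$ is constant on $[up-ur,up+ur]$. If the constant is $0$, then $f_w(p\pm r)=0$. Otherwise the interval contains no half-integer, so $[up-ur]=[up+ur]$. Either way $f_w(p-r)=f_w(p+r)$.

\emph{Case 2: $m=up\in\Z$.} Then $\psi(m\pm ur)=\psi(ur)$, and we may assume that this number is nonzero. Put $b=[ur]\ge0$, so that $[m\pm ur]=m\pm b$. We must show that $c_n(m-b)=c_n(m+b)$. This is trivial if $b=0$. Otherwise \eqref{eq:u} gives
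\[1\le b\le2ur<N^{9n-4\ell}.\]
Since $3\ell\ge n+1$, it follows that
\[v(b)+2\le 9n-4\ell+1\le8n-\ell .\]
But $m=qN^{8n}p\in N^{8n-\ell}\Z$. Hence $m\pm b\equiv\pm b\pmod{N^{v(b)+2}}$. By Lemma~\ref{lem:colour}(a), $v(m\pm b)=v(b)$ and $c(m\pm b)=c(b)$. Therefore $c_n(m-b)=c_n(m+b)$.
\end{proof}

By Lemma~\ref{lem:key} there are continuous maps $g_w\colon D\to\R^C$ and $\rho_w\colon D\to[0,\infty)$ with
\begin{equation}\label{eq:split}
f_w(t)=g_w(\pi(t))+\rho_w(\pi(t))\,e_*\qquad(t\in\R).
\end{equation}
Let $K_w=\rho_w^{-1}(0)\subset D$. Since $\eta<\frac14$, we can choose $t_0\in[\frac14,\frac12]\setminus B$. Put $o=\pi(t_0)$.

\begin{lemma}\label{lem:zero}
For every $w=(n,q)\in W$, the set $K_w$ is connected and contains $o$, and $\dist(x,K_w)\le N^{-8n}$ for all $x\in D$.
\end{lemma}

\begin{proof}
Write $u=u_w$. By \eqref{eq:psi}, the set where $\rho_w\circ\pi>0$ is the union of the intervals
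\[I_p=(p-\eps/u,\ p+\eps/u),\qquad p\in u^{-1}N^{7n}\Z .\]
These intervals have disjoint closures. By \eqref{eq:u},
\[u^{-1}N^{7n}\Z=q^{-1}N^{-n}\Z\subset N^{-2n}\Z,\qquad \eps/u<N^{-8n}.\]
So the endpoints of each $I_p$ form a folding pair of level $2n$.

The complement $Z$ of $\bigcup_pI_p$ is the union of a doubly infinite sequence of closed intervals. We have just shown that the images under $\pi$ of consecutive ones meet. Hence $K_w=\pi(Z)$ is connected. Every real number is within $\eps/u$ of $Z$, which gives the distance bound. Finally, $I_p\subset B$ if $p\notin\Z$, and $I_p$ misses $[\frac14,\frac12]$ if $p\in\Z$. Thus $t_0\in Z$ and $o\in K_w$.
\end{proof}

\section{Splitting small branches}

Give $E=D\times(\R^C)^W$ the product topology. It is metrizable because $W$ is countable. For $\gamma\in C^W$ define
\[\iota_\gamma\colon D\to E,\qquad \iota_\gamma(x)=\bigl(x,\ (\rho_w(x)\,e_{\gamma(w)})_{w\in W}\bigr),\]
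and let $D^*=\bigcup_{\gamma\in C^W}\iota_\gamma(D)$.

\begin{lemma}\label{lem:split}
$D^*$ is a dendrite.
\end{lemma}

\begin{proof}
The space $D^*$ is a continuous image of $D\times C^W$, so it is compact. The connected sets $\iota_\gamma(D)$ all contain $(o,0)$, so $D^*$ is connected. We verify the criterion (T2).

Let $a=\iota_\alpha(x)$ and $b=\iota_\beta(y)$ be distinct points, named so that $d(o,x)\ge d(o,y)$. Then $a\notin\iota_\beta([o,y])$. Indeed, otherwise $x\in[o,y]$, which forces $x=y$ and $a=b$. In particular $x\ne o$. Since $\iota_\beta([o,y])$ is compact, we can choose $z\in[o,x]\setminus\{o,x\}$ so close to $x$ that
\begin{equation}\label{eq:z}
\iota_\alpha(z)\notin\iota_\beta([o,y]).
\end{equation}
We show that $\iota_\alpha(z)$ separates $a$ from $b$.

Let
\[V=\{x'\in D: z\in[o,x']\}=\{x'\in D: d(o,x')=d(o,z)+d(z,x')\}.\]
This closed set contains $x$ and does not contain $o$. If $x'\in V$ and $d(x',x'')<d(x',z)$, then $x''\in V$, because $[o,x']\subset[o,x'']\cup[x'',x']$ and $z\notin[x'',x']$. So $V\setminus\{z\}$ is open.

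Let $J=\{w\in W:\rho_w(z)>0\}$. For $w\in J$ we have $z\notin K_w$, so $K_w\cap V$ is open and closed in $K_w$. As $K_w$ is connected and contains $o$, this intersection is empty. Thus
\begin{equation}\label{eq:positive}
\rho_w>0\ \text{ on } V\qquad\text{for all }w\in J.
\end{equation}
Since $V$ is a neighbourhood of $x$, Lemma~\ref{lem:zero} shows that $K_w$ meets $V$ for all but finitely many $w$. Hence $J$ is finite.

Consider the compact set
\[Q=\{\iota_\gamma(x'): x'\in V,\ \gamma|_J=\alpha|_J\}.\]
By the definition of $J$, its only point with first coordinate $z$ is $\iota_\alpha(z)$. Together with \eqref{eq:positive} this gives
\[Q\setminus\{\iota_\alpha(z)\}=\bigl\{(x',(y_w))\in D^*:\ x'\in V\setminus\{z\},\ \langle y_w,e_{\alpha(w)}\rangle>0\text{ for all }w\in J\bigr\}.\]
This set is open in $D^*$ because $J$ is finite. So it is both open and closed in $D^*\setminus\{\iota_\alpha(z)\}$, and it contains $a$.

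If $b$ were in $Q$, then $z\in[o,y]$ and, by \eqref{eq:positive}, $\beta|_J=\alpha|_J$. This would give $\iota_\alpha(z)=\iota_\beta(z)$, contrary to \eqref{eq:z}. So $b\notin Q$, and $\iota_\alpha(z)$ separates $a$ from $b$.
\end{proof}

\section{Proofs of Theorems \ref{thm:convex} and \ref{thm:dendrite}}

\begin{proof}[Proof of Theorem \ref{thm:dendrite}]
\emph{Step 1: the dendrite.} For $t\ge1$ put
\[\varphi(t)=\psi(t)\,e_{c([t])}\in\R^C,\qquad \Phi(t)=\bigl(\pi(t),\ (\varphi(u_wt))_{w\in W}\bigr)\in E .\]
Both maps are continuous on $[1,\infty)$, since $\psi$ vanishes near the half-integers. Let $Y$ be the closure of $\Phi([1,\infty))$ in $E$. It is connected.

By \eqref{eq:split} and the definition of $c_n$, for $t\ge 1$ and $w=(n,q)$ we have
\[\varphi(u_wt)=g_w(\pi(t))+\rho_w(\pi(t))\,e_{c([u_wt])}.\]
Indeed, if $N^{7n}\nmid[u_wt]$, the first term on the right equals $\varphi(u_wt)$ and the second is $0$. Otherwise the roles are reversed. Hence the homeomorphism
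\[E\to E,\qquad (x,(y_w))\mapsto\bigl(x,(y_w-g_w(x))\bigr)\]
sends $\Phi([1,\infty))$ into $D^*$. It therefore sends $Y$ onto a closed connected subset of $D^*$. By Lemma~\ref{lem:split} and (T2), $Y$ is a dendrite.

\smallskip
\emph{Step 2: the maps.} Let $1\le i\le k$. If $(n,q)\in W$, then $(n+1,iq)\in W$. Also $iA=u_{(1,i)}$. So we can define a continuous map $F_i\colon E\to E$ by
\[F_i\bigl(x,\ (y_{(n,q)})_{(n,q)\in W}\bigr)=\bigl(M_{iA}(x),\ (y_{(n+1,\,iq)})_{(n,q)\in W}\bigr).\]
Since $u_{(n+1,iq)}=iA\,u_{(n,q)}$, we have
\begin{equation}\label{eq:shift}
F_i(\Phi(t))=\Phi(iAt)\qquad(t\ge1).
\end{equation}
By density, $F_i(Y)\subset Y$ and $F_iF_j=F_jF_i$ on $Y$.

\smallskip
\emph{Step 3: there are no coincidences.} Suppose that $F_i(\zeta)=F_j(\zeta)$, where $\zeta\in Y$ and $i<j$. Write $\zeta=\lim_{\nu}\Phi(t_\nu)$ with $t_\nu\ge1$. Passing to a subsequence, assume that $t_\nu$ converges modulo $1$ to some $\theta\in\R$. The first coordinate of $\zeta$ is $\pi(\theta)$, so $\pi(iA\theta)=\pi(jA\theta)$. We claim that
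\begin{equation}\label{eq:claim}
\|A^n\theta\|\to0\qquad(n\to\infty).
\end{equation}

Let $n\ge1$ and $0\le a\le n$, and put $y=2^aA^{n+1}\theta$. Since $(n,2^a)\in W$, we may apply $M_{2^aA^n}$ to get $\pi(iy)=\pi(jy)$. As $\lambda$ is admissible, $\lambda(iy)=\lambda(jy)$. By \eqref{eq:lambda}, the numbers $\|iy\|$ and $\|jy\|$ differ by at most $\eta$. So $\|(j\pm i)y\|\le\eta$ for one of the signs. Since $j\pm i$ divides $N$, we obtain $\|Ny\|\le N\eta<\frac14$.

Thus $\xi=NA^{n+1}\theta$ satisfies $\|2^a\xi\|<\frac14$ for $a=0,\dots,n$. Now $\|2s\|=2\|s\|$ whenever $\|s\|\le\frac14$. So $2^n\|\xi\|=\|2^n\xi\|<\frac14$, and
\[\|A^{n+2}\theta\|\le(A/N)\|\xi\|\le A\,2^{-n}.\]
This proves \eqref{eq:claim}.

Fix $n\ge1$ with $\|A^{n+1}\theta\|<1/(20k)$. For all large $\nu$ we can write
\[A^{n+1}t_\nu=m_\nu+\delta_\nu,\qquad m_\nu\in\Z,\quad m_\nu\ge1,\quad|\delta_\nu|<1/(20k).\]
By \eqref{eq:shift}, the coordinates with index $(n,1)$ of $F_i(\Phi(t_\nu))$ and $F_j(\Phi(t_\nu))$ are
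\[\psi(i\delta_\nu)\,e_{c(im_\nu)}\qquad\text{and}\qquad\psi(j\delta_\nu)\,e_{c(jm_\nu)} .\]
By \eqref{eq:lambda}, both vectors have norm at least $\frac1{20}$. By Lemma~\ref{lem:colour}(b), they are orthogonal. So they are at distance at least $\frac1{20}$. Letting $\nu\to\infty$ contradicts $F_i(\zeta)=F_j(\zeta)$.

\smallskip
\emph{Step 4: surjectivity.} Let $H=F_1\circ\dots\circ F_k$ and $X=\bigcap_{n\ge0}H^n(Y)$. This is a decreasing intersection of subcontinua of $Y$, hence a subcontinuum, hence a dendrite. By commutativity $F_i(X)\subset X$, and by compactness $H(X)=X$. Therefore $X=H(X)\subset F_i(X)$ for each $i$. The restrictions of $F_1,\dots,F_k$ to $X$ have all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
(a) The set $K$ contains a nondegenerate triangle $T$, which is homeomorphic to $[0,1]^2$. As $K$ is compact Hausdorff, the Tietze extension theorem gives a retraction of $K$ onto $T$. By (T3), the dendrite $X$ of Theorem~\ref{thm:dendrite} can be embedded in $T$, and is then a retract of $T$. So there is a retraction $R\colon K\to X$. Put $G_i=F_i\circ R$. Then
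\[G_iG_j=F_iF_jR=F_jF_iR=G_jG_i,\]
and the points $G_i(x)=F_i(R(x))$, $1\le i\le k$, are distinct for every $x\in K$.

(b) We recall the classical argument. Identify $K$ with a compact interval, possibly a point. If commuting maps $F,G$ have no coincidence point, we may assume that $F<G$ everywhere. Let $x$ be the largest fixed point of $F$. Then $G(x)$ is also fixed by $F$, and $G(x)>F(x)=x$, a contradiction.
\end{proof}

\section{Analytic examples}

This section is independent of the preceding ones. On $S^3\subset\mathbb C^2$ let
\[\alpha(z,w)=(-z,w),\qquad\beta(z,w)=(z,e^{2\pi i/3}w),\qquad\sigma=\alpha\beta .\]
The rotation $\sigma$ has no fixed point on $S^3$. It generates the group $\Gamma=\langle\alpha,\beta\rangle$ of order $6$. Conner and Floyd \cite{CF} used equivariant maps of degree zero for such actions. We need an equivariant map that omits a point.

\begin{lemma}\label{lem:CF}
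There is a real-analytic map $h\colon S^3\to S^3$ that commutes with $\sigma$ and is not surjective.
\end{lemma}

\begin{proof}
Let $\Delta\subset S^3$ be the join of the arcs
\[\{(e^{is},0):0\le s\le\pi\}\quad\text{and}\quad\{(0,e^{is}):0\le s\le2\pi/3\}.\]
It is a tetrahedron. Its six translates under $\Gamma$ are the $3$-cells of a cell decomposition of $S^3$, whose $2$-skeleton is
\[\Sigma=\{(z,w)\in S^3: z\in\R\ \text{ or }\ w^3\in[0,\infty)\}.\]
The twelve $2$-cells form two free orbits. These are represented by the faces $P$ and $Q$ of $\Delta$ on which $z\ge0$ and $w\ge0$, respectively. With suitable orientations,
\begin{equation}\label{eq:boundary}
\partial\Delta=(1-\alpha)P+(1-\beta)Q .
\end{equation}
The group $H_3(S^3,\Sigma)$ is the free $\Z\Gamma$-module on $[\Delta]$. The fundamental class of $S^3$ maps to $\nu[\Delta]$, where $\nu=\sum_{g\in\Gamma}g$. In particular $\nu[\partial\Delta]=0$ in $H_2(\Sigma)$. As the $2$-skeleton of $S^3$, the space $\Sigma$ is simply connected, so $\pi_2(\Sigma)=H_2(\Sigma)$ by the Hurewicz theorem.

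The map
\[h_0(z,w)=\frac{(z^3,\bar w^2)}{|(z^3,\bar w^2)|}\]
is $\Gamma$-equivariant, has degree $-6$, and sends $\Sigma$ into $\Sigma$. Write $(h_0)_*[\Delta]=a[\Delta]$ with $a\in\Z\Gamma$. By equivariance $\nu a=-6\nu$, so the coefficients of $a$ sum to $-6$. Hence $a+\nu$ lies in the augmentation ideal, which is generated by $1-\alpha$ and $1-\beta$. The class of $h_0|_{\partial\Delta}$ in $\pi_2(\Sigma)$ is therefore
\[a[\partial\Delta]=(a+\nu)[\partial\Delta]=(1-\alpha)\xi_1+(1-\beta)\xi_2\]
for some $\xi_1,\xi_2\in\pi_2(\Sigma)$.

Modify $h_0|_\Sigma\colon\Sigma\to\Sigma$ in the interior of $P$ by adding a sphere of class $-\xi_1$, and in the interior of $Q$ by adding a sphere of class $-\xi_2$. Make the corresponding changes on the translates of $P$ and $Q$. The new map is equivariant, and by \eqref{eq:boundary} its restriction to $\partial\Delta$ is null-homotopic in $\Sigma$. Extend it to a map $\Delta\to\Sigma$, and then equivariantly over the other $3$-cells. This gives an equivariant map $h_1\colon S^3\to\Sigma$.

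Fix $y\in S^3\setminus\Sigma$. Approximate $h_1$ uniformly on $S^3$ by a polynomial map $p\colon\R^4\to\R^4$. The polynomial map $\tilde p=\frac16\sum_{g\in\Gamma}g^{-1}\circ p\circ g$ is equivariant and approximates $h_1$ at least as well. If the approximation is close enough, $h=\tilde p/|\tilde p|$ is defined on $S^3$ and omits $y$. It is real-analytic and equivariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Take $h$ from Lemma~\ref{lem:CF} and $y\notin h(S^3)$. Let $s\colon S^3\setminus\{y\}\to\R^3$ be stereographic projection, rescaled so that the compact set $s(h(S^3))$ lies in the open unit ball. Define real-analytic self-maps of $\R^3$ by
\[F=s\circ h\circ s^{-1},\qquad G=s\circ h\circ\sigma\circ s^{-1}.\]
Since $h\sigma=\sigma h$ and $\sigma^6=\mathrm{id}$, we have
\[FG=s\,h^2\sigma\, s^{-1}=GF,\qquad G^6=s\,h^6s^{-1}=F^6 .\]
If $F(x)=G(x)$, then $h(s^{-1}(x))$ is fixed by $\sigma$, which is impossible. For $d>3$, use the maps $(x,x')\mapsto(F(x),0)$ and $(x,x')\mapsto(G(x),0)$ on $\R^3\times\R^{d-3}$.
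\end{proof}

\end{document}
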